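\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newcommand{\pf}{\noindent{\it Proof:\ \ }}
\newcommand{\qed}{\hfill$\square$\par\medskip}
\numberwithin{equation}{section}

\title{Compact Hermite-Lorentz space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that every compact pseudo-K\"ahler manifold of index $2$ and non-zero
constant holomorphic sectional curvature is geodesically complete. This is the
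complex counterpart of Klingler's theorem on Lorentzian space forms. Nothing is
assumed about the developing map or the holonomy group. It follows that positive
curvature does not occur, and that in negative curvature the manifold is a
quotient of complex anti-de Sitter space.
\end{abstract}

\tableofcontents

\section{Introduction}
Cort\'es and Sch\"afer \cite{CS} classified the complete simply connected flat
nearly pseudo-K\"ahler manifolds and found that the strict ones have index at
least $6$. The smallest index of an indefinite almost Hermitian metric is $2$,
and such metrics are called {\it Hermite-Lorentz} \cite{BZ}. In this signature
strict nearly K\"ahler structures are therefore curved. The basic compact examples
live on the twistor spaces of quaternionic hyperbolic manifolds, cf.\ \cite{S}.
They are obtained from a pseudo-K\"ahler metric of constant negative holomorphic
sectional curvature by rescaling the fibres and reversing the complex structure
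along them. This paper is about compact pseudo-K\"ahler manifolds of that kind.

A global classification of space forms needs geodesic completeness, and for an
indefinite metric this does not follow from compactness. Finding geometric
conditions under which it does is a well-known problem \cite{BM}. Carri\`ere
\cite{Ca} solved it for flat Lorentzian manifolds and Klingler \cite{K1} for
Lorentzian manifolds of non-zero constant curvature. Both proofs rest on
convexity: the obstructions to completeness are real hypersurfaces, which
separate the model space.

In higher index the published results need additional hypotheses. The closest to
ours is due to Tholozan \cite{T}, who treats flat Hermite-Lorentz manifolds and
manifolds modelled on a Lie group of rank one, assuming that the developing map
is injective. Diaf, Galiay and Hanounah \cite{DGH1,DGH2} obtain results on flat
manifolds under the same assumption, and Hanounah \cite{H} treats a class of
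locally symmetric pp-waves of signature $(2,2)$. For complex surfaces one can use
the classification of projective structures \cite{K2}. The difficulty in the
Hermite-Lorentz case is that the obstructions are \emph{complex} hypersurfaces.
The developing map may wind around them, and convexity is lost.

The paper is organised as follows. In Section \ref{basic} we attach to a tangent
vector $v$ the largest round disc, in the complex line tangent to $v$, which
lifts to the universal cover. We write $1/F(v)$ for its radius. The main fact is
that $F$ has explicit local minorants (Proposition \ref{support}).

Section \ref{results} contains the completeness theorem (Theorem \ref{main}). Its
central step is a maximum principle, which takes the place of convexity. We
minimise $F$ over the unit timelike vectors at a point and maximise the result
over the manifold. A second order computation then shows that at every point
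some timelike or null direction is unobstructed (Proposition \ref{maxprin}).
If the manifold were incomplete, this would produce a vector field of non-zero
constant divergence, which a compact manifold cannot carry. We end with the
resulting uniformisation (Corollaries \ref{positive} and \ref{negative}).

Several ideas are borrowed. That an incomplete geodesic determines a degenerate
hyperplane goes back to Carri\`ere \cite{Ca}. Volume arguments like our last step
are used in \cite{K1,T}. The Lipschitz regularity of foliations by degenerate
geodesic hypersurfaces is familiar from Zeghib's work \cite{Z}. Finally, $1/F$ is
a version of the Hartogs radius of complex analysis.

\section{Basic facts about compact Hermite-Lorentz space forms}\label{basic}

\begin{Def}
A {\sf Hermite-Lorentz space form} is a connected pseudo-K\"ahler manifold
$(M,g,J)$ of signature $(2n,2)$, $n\ge1$, with non-zero constant holomorphic
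sectional curvature. We scale the metric so that this constant is $4\kappa$ with
$\kappa=\pm1$. Completeness is not assumed.
\end{Def}

Let $E=\bC^{n+2}$ carry a Hermitian form $\ip{\cdot}{\cdot}$, linear in the first
argument, of signature $(n+1,1)$ if $\kappa=1$ and $(n,2)$ if $\kappa=-1$.
Orthogonality always refers to this form. A non-zero vector $z$ is {\sf timelike},
{\sf null} or {\sf spacelike} if $\ip zz$ is negative, zero or positive. It is
{\sf causal} if it is timelike or null. The model space is
\[ Y=\{[z]\in\bP(E)\mid \kappa\ip zz>0\}. \]
It is complete and simply connected. For $\kappa=-1$ it is called {\sf complex
anti-de Sitter space}. Every Hermite-Lorentz space form $M$ is locally isomorphic
to $Y$ \cite{BR}. Hence there is a holomorphic local isometry $\dev:\tM\to Y$,
which is equivariant for a representation of $\Gamma=\pi_1(M)$ in $PU(E)$. It is
bijective if $M$ is complete.

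\emph{From now on $M$ is compact.} We use the same letter for a point $x\in\tM$
and for a vector representing $\dev(x)$ with $\ip xx=\kappa$. Then
$T_x\tM=x^\perp$, which has signature $(n,1)$. Lifts are always taken with respect
to $\dev$. On a connected domain a lift is determined by one of its values. We
shall often use the following remark.
\begin{equation}\label{transv}
\begin{minipage}{0.82\textwidth}
If $v\in T_x\tM$ is timelike, then $\{x,v\}^\perp$ is positive definite. So no
causal vector is orthogonal to both $x$ and $v$.
\end{minipage}
\end{equation}

Let $\mathcal D\subset T\tM$ consist of the vectors $v\in T_x\tM$ for which the
path $[x+tv]$, $0\le t\le1$, lies in $Y$ and has a lift starting at $x$. This set
is open, and the end point of the lift depends smoothly on $v$.

\begin{Def}
For $v\in T\tM$ we put
\[ F(v)=\frac1{\sup\{r\mid \zeta v\in\mathcal D\text{ for all }\zeta\in\bC,\ |\zeta|<r\}},
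\qquad F_0(v)=\sqrt{\max(0,-\kappa\ip vv)} . \]
\end{Def}

The function $F$ is finite, $\Gamma$-invariant and upper semicontinuous, and
$F(\lambda v)=|\lambda|F(v)$. Since $F_0$ is the corresponding function of $Y$,
we have $F\ge F_0$. The geodesic of $Y$ with initial velocity $v$ is a
reparametrisation of $[x+tv]$ for all times $\tau$ with
$\tau^2|\ip vv|<\pi^2/4$, and $\ip vv$ is constant along it. Therefore
\begin{equation}\label{criterion}
F=F_0\quad\Longrightarrow\quad M\text{ is complete.}
\end{equation}

\begin{Prop}\label{support}
Let $v\in T_x\tM$ satisfy $F(v)>F_0(v)$. Then there is a null vector $\xi\in E$
with $\ip x\xi\neq0$ such that
\begin{equation}\label{minorant}
F(v')\ \ge\ \left|\frac{\ip{v'}\xi}{\ip{x'}\xi}\right|
\end{equation}
for all $v'\in T_{x'}\tM$ in a neighbourhood of $v$ in $T\tM$, with equality at
$v$. If $v$ varies in a compact set of timelike vectors with $F>F_0$, then $\xi$
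can be chosen so that the neighbourhood has uniform size.
\end{Prop}

Any null vector with the properties in the first assertion will be called a
{\sf support vector} of $v$.

The proof needs some notation and two lemmas. The timelike complex lines in a
tangent space form a ball, so $M$ carries a smooth field of such lines. Fix one,
and let $e_x\in T_x\tM$ be a generator with $\ip{e_x}{e_x}=-1$. Let $\|\cdot\|_x$
be the positive definite Hermitian norm on $E$ for which $x$, $e_x$ and an
orthonormal basis of $\{x,e_x\}^\perp$ form an orthonormal basis. Its restrictions
to the tangent spaces define a $\Gamma$-invariant, hence complete, Riemannian
metric $h$ on $\tM$. As $M$ is compact, there is $r_0>0$ such that each set
\[ B_x=\{[x+z]\mid \|z\|_x<r_0\} \]
lies in $Y$ and has a lift $s_x:B_x\to\tM$ through $x$ which stays within
$h$-distance $1$ of $x$. The point $s_x(u)$ depends continuously on $(x,u)$.

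We also fix one positive definite Hermitian norm $|\cdot|$ on $E$ and give
$\bP(E)$ its Fubini-Study distance.

\begin{Lem}\label{estimates}
For every compact $K\subset Y$ there are $C,\epsilon>0$ such that the following
holds whenever $\dev(x)\in K$ and $v\in T_x\tM$.
\begin{enumerate}
\item[(i)] $B_x$ contains every point of the hyperplane $\bP(e_x^\perp)$ within
distance $\epsilon$ of $[x]$.
\item[(ii)] The derivatives along $v$ of $[e_x]\in\bP(E)$ and of $1/|e_x|$ have
norm at most $C\|v\|_x/|e_x|$.
\item[(iii)] $\|v\|_x\le C|v|+C|\ip v{e_x}|$ and $\|v\|_x\le C|e_x|\,|v|$.
\end{enumerate}
\end{Lem}
\pf The vectors $x$ are bounded over $K$, and $|e_x|$ is bounded below. For
$z\perp e_x$ we have $\|z\|_x^2=\ip zz+(1-\kappa)|\ip zx|^2\le C|z|^2$, which gives
(i). The identity $\|v\|_x^2=\ip vv+2|\ip v{e_x}|^2$ gives (iii).

For (ii), choose $e_x$ smoothly near the given point and write its derivative
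along $v$ as $i\lambda e_x+ax+f$, with $\lambda$ real and $f\perp x,e_x$. The
first term changes neither $[e_x]$ nor $|e_x|$. The quantity $\|ax+f\|_x$ is
$\Gamma$-invariant, so it is at most $C\|v\|_x$.

Fix a continuous field of positive definite hyperplanes in $TY$. Write
$f=f'+\mu e_x$ with $f'$ in the hyperplane at $[x]$. Then
$0\le\ip{f'}{f'}=\ip ff-|\mu|^2$. Hence $|\mu|\le\|f\|_x$, and
$|f'|\le C\|f\|_x$ over $K$. Thus $ax+f$ has norm at most $C\|v\|_x$ modulo
$\bC e_x$, and at most $C|e_x|\,\|v\|_x$ altogether. These two bounds give (ii).
\qed

\begin{Lem}[cf.\ Carri\`ere \cite{Ca}]\label{ends}
Let $c:[0,1)\to\tM$ be a path without limit such that $\dev\circ\, c$ extends to a
smooth path $[0,1]\to Y$ with end point $y$. Then $c$ leaves every compact set.
The map $t\mapsto[e_{c(t)}]$ is Lipschitz and tends to a null line $[\xi]$
orthogonal to $y$. The path $\dev\circ\, c$ is not contained in $\bP(\xi^\perp)$.
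\end{Lem}
\pf If $c$ had an accumulation point as $t\to1$, a local inverse of $\dev$ at that
point would extend $c$. So $c$ leaves every compact set.

By Lemma \ref{estimates} (ii) and (iii), $[e_{c(t)}]$ is Lipschitz. It has a causal
limit $[\xi]$ orthogonal to $y$. If $\xi$ were timelike, $|e_{c(t)}|$ would be
bounded. Then $c$ would have finite $h$-length by (iii), and would converge. So
$\xi$ is null and $|e_{c(t)}|\to\infty$.

Consequently the positive function
$\varphi(t)=1/|e_{c(t)}|+\dist([e_{c(t)}],[\xi])$ tends to $0$. Suppose the path
lies in $\bP(\xi^\perp)$. Then $\dot c\perp\xi$, so (iii) gives
$\|\dot c\|_{c}\le C|e_{c}|\varphi$, and (ii) gives $|\dot\varphi|\le C\varphi$
almost everywhere. But then $\varphi$ cannot tend to $0$ in finite time.
\qed

\pf (of Proposition \ref{support}) Since $\mathcal D$ is open, there is $\zeta_0$
with $|\zeta_0|=1/F(v)$ and $\zeta_0v\notin\mathcal D$. The path $[x+t\zeta_0v]$,
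$0\le t\le 1$, lies in $Y$ because $F(v)>F_0(v)$. Its lift $c$ is defined exactly
on $[0,1)$. Let $\xi$ be given by Lemma \ref{ends}. Then
$\ip{x+\zeta_0v}\xi=0$. By the last assertion of that lemma, $\ip x\xi$ and
$\ip v\xi$ are both non-zero. This gives equality in \eqref{minorant} at $v$.

We now slide $c$ along the hyperplanes $\bP(e_{c(t)}^\perp)$ into a nearby complex
line. Write $e_t=e_{c(t)}$ and choose $t_0<1$ such that $|\ip v{e_t}|/|e_t|$ is
bounded below on $[t_0,1)$. For $(x',v')$ at a small distance $\delta$ from
$(x,v)$ put
\[ \zeta(t)=-\frac{\ip{x'}{e_t}}{\ip{v'}{e_t}}\quad(t_0\le t<1),\qquad
\zeta'=\lim_{t\to1}\zeta(t)=-\frac{\ip{x'}\xi}{\ip{v'}\xi}. \]
The quotient is a smooth function of $(x',v',[e_t])$, and it equals $t\zeta_0$ for
$(x',v')=(x,v)$. As $[e_t]$ is Lipschitz, both the size and the Lipschitz constant
of $\zeta(t)-t\zeta_0$ are $O(\delta)$. Hence
\[ \zeta(t)=t\zeta'+(1-t)\,O(\delta), \]
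and so $|\zeta(t)|\le|\zeta'|$ if $\delta$ is small.

By Lemma \ref{estimates} (i) the path $c'(t)=s_{c(t)}([x'+\zeta(t)v'])$ is defined.
It stays within $h$-distance $1$ of $c$, so it leaves every compact set. For small
$\delta$ its initial point $c'(t_0)$ is the end point of the lifted segment with
initial vector $\zeta(t_0)v'$, since both points are close to $c(t_0)$ and have
the same image in $Y$.

Suppose $F(v')<1/|\zeta'|$. Then the closed disc $[x'+\zeta v']$,
$|\zeta|\le|\zeta'|$, lifts through $x'$. By uniqueness of lifts its compact image
contains $c'$, a contradiction. This proves \eqref{minorant}.

It follows that $F$ is lower semicontinuous where $F>F_0$. Elsewhere this is clear
from $F\ge F_0$. So $F$ is continuous. Now let $v$ vary in a compact set of
timelike vectors with $F>F_0$. The paths $\dev\circ\, c$ stay in a compact subset
of $Y$, and $|\zeta_0|$ is bounded above and below. By \eqref{transv} we may take
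$t_0=0$, with a uniform lower bound. All constants above are then uniform.
\qed

\begin{Cor}\label{convex}
The function $F$ is continuous. It is convex on a segment in $T_x\tM$ if $F>F_0$
at all interior points of the segment, and also if $F_0$ is constant on the
segment.
\end{Cor}
\pf Continuity was just shown. At every interior point of the segment, $F$ is
touched from below, locally, by a convex function. This is either the right hand
side of \eqref{minorant} or the constant $F_0$. A continuous function with this
property is convex.
\qed

For a non-zero $\xi\in E$ consider the function
\[ \beta_\xi([z])=\log\frac{|\ip z\xi|^2}{|\ip zz|}\qquad\text{on }Y\setminus\bP(\xi^\perp). \]
Its gradient depends only on $[\xi]$. At $x$ it is a complex multiple of the
projection of $\xi$ to $x^\perp$. The form $i\partial\bar\partial\beta_\xi$ is a
non-zero constant multiple of the K\"ahler form. Taking the trace gives
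\begin{equation}\label{div}
\operatorname{div}\grad\beta_\xi=c_0\neq0,
\end{equation}
where $c_0$ depends only on $n$ and $\kappa$.

\begin{Lem}\label{fixed}
There is no $\Gamma$-invariant point $[\xi]\in\bP(E)$ with $\ip x\xi\ne0$ for all
$x\in\tM$.
\end{Lem}
\pf Otherwise $\grad\beta_\xi$ would define a vector field on the compact manifold
$M$, and \eqref{div} would contradict the divergence theorem.
\qed

\section{Completeness results for compact Hermite-Lorentz space forms}\label{results}

\begin{Th}\label{main}
Every compact pseudo-K\"ahler manifold of signature $(2n,2)$ with non-zero constant
holomorphic sectional curvature is geodesically complete.
\end{Th}

For both signs of the curvature the proof starts from the following proposition.

\begin{Prop}\label{maxprin}
At every $x\in\tM$ there is a causal vector $v$ with $F(v)=F_0(v)$. If $\kappa=1$,
it can be chosen timelike.
\end{Prop}
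\pf Let $U$ be the set of points at which $F>F_0$ on all causal vectors. Put
\[ m(x)=\inf\{F(e)\mid e\in T_x\tM,\ \ip ee=-1\}. \]
Then $m\ge m_0$, where $m_0=1$ if $\kappa=1$ and $m_0=0$ if $\kappa=-1$. At a point
of $U$ the function $F$ is positive on null vectors. So it is proper on the unit
timelike vectors, locally uniformly in the point. Hence the infimum is attained
and $m>m_0$ on $U$.

Conversely, suppose that $m(x)>0$ and that $F>F_0$ on all timelike vectors at $x$.
Then $x\in U$. Indeed, let $\nu$ be null with $F(\nu)=0$, and take a timelike $e$
with $\ip e\nu<0$. Corollary \ref{convex} gives $F(e+t\nu)\le F(e)$ for $t>0$,
while $\ip{e+t\nu}{e+t\nu}\to-\infty$. This contradicts $m(x)>0$. We conclude that
$U=\{m>m_0\}$, and that both assertions follow once $U$ is shown to be empty.

Assume that $U\neq\emptyset$. The function $m$ is upper semicontinuous and
$\Gamma$-invariant, so it has a maximum $1/\rho$ at some $x\in U$. Note that
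$1-\kappa\rho^2>0$. Let $e$ realise the infimum at $x$, and put
$V=\{x,e\}^\perp$. We may assume that $|v|^2=\ip vv$ on $V$.

\smallskip\noindent
{\bf Step 1: balancing the support vectors.}
The function $v\mapsto F(e+v)$ is convex on the unit ball of $V$, and it is at
least $F(e)\sqrt{1-|v|^2}$. Therefore
\begin{equation}\label{min}
F(e+v)\ge F(e).
\end{equation}
In particular $\bC e$ is the only minimising line at $x$. Since $m(x')\le m(x)$,
the minimising lines at $x'$ tend to $\bC e$ as $x'\to x$.

Fix a sufficiently small neighbourhood of $e$ in $T\tM$. Let $\Xi$ be the set of
support vectors $\xi$ of $e$ with $\ip e\xi=1$ for which \eqref{minorant} holds on
this neighbourhood. It is compact. Given $v\in V$, take support vectors $\xi_t$ of
$e+tv$ for small $t>0$, with neighbourhoods of uniform size. By \eqref{min} and
convexity, $F(e+tv)$ is non-decreasing in $t$. So
$\re(\ip v{\xi_t}/\ip{e+tv}{\xi_t})\ge0$. In the limit $t\to0$ we obtain
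$\xi\in\Xi$ with $\re\ip v\xi\ge0$. As $v$ was arbitrary, the separation theorem
provides finitely many $\xi_j\in\Xi$ and weights $c_j>0$ with
\begin{equation}\label{balance}
\sum c_j=1,\qquad \sum c_j\,a_j=0,\qquad\text{where } a_j=\ip v{\xi_j},
\end{equation}
for all $v\in V$. We have $\ip x{\xi_j}=\rho\bar\theta_j$ with $|\theta_j|=1$.
Since $\xi_j$ is null, its component in $V$ has square norm $1-\kappa\rho^2$. Thus
\begin{equation}\label{CS}
|a_j|^2\le(1-\kappa\rho^2)\,|v|^2 .
\end{equation}

\smallskip\noindent
{\bf Step 2: a timelike variation.}
Move $x$ to $[x+se]$ with $s\in\bC$ small. A minimising line there is spanned by
$e+\kappa\bar sx+v$ with $v\in V$, and $v\to0$ as $s\to0$. Put
$\sigma_j=s\theta_j$ and $p_j=\re\sigma_j$. We normalise the two vectors and
combine \eqref{minorant} with $m\le1/\rho$. This gives
\[ |1+\kappa\rho\bar\sigma_j+a_j|^2\,\Big(1-\frac{|v|^2}{1-\kappa|s|^2}\Big)^{-1}
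\ \le\ |1+\sigma_j/\rho|^2 . \]
With $k=(1-\kappa\rho^2)/\rho>0$ this becomes
\begin{equation}\label{key}
2(\re a_j-kp_j)+|a_j+\kappa\rho\bar\sigma_j|^2+(1+o(1))\,|v|^2\ \le\ |s|^2/\rho^2 .
\end{equation}
Summing with the weights $c_j$ yields
$-2k\sum c_jp_j+(1+o(1))|v|^2\le|s|^2/\rho^2$ for all small $s$. Hence
\begin{equation}\label{theta}
\sum c_j\theta_j=0\qquad\text{and}\qquad v=O(|s|).
\end{equation}
The numbers $\re a_j-kp_j$ now have weighted sum zero, and by \eqref{key} each is
at most $|s|^2/(2\rho^2)$. So $\re a_j=kp_j+O(|s|^2)$. Using
$k+\kappa\rho=1/\rho$ and \eqref{CS}, we get
\[ |a_j+\kappa\rho\bar\sigma_j|^2\ge\frac{p_j^2}{\rho^2}-O(|s|^3),\qquad
|v|^2\ge\frac{(1-\kappa\rho^2)\,p_j^2}{\rho^2}-O(|s|^3). \]
Inserting this in \eqref{key} and summing again gives
\[ (2-\kappa\rho^2)\sum c_jp_j^2\ \le\ |s|^2+o(|s|^2). \]
Either for real $s$ or for imaginary $s$ we have $\sum c_jp_j^2\ge|s|^2/2$. If
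$\kappa=-1$, this is a contradiction.

\smallskip\noindent
{\bf Step 3: a spacelike variation.}
Let $\kappa=1$. Move $x$ to $[x+w]$ with $w\in V$ small. A minimising line there is
spanned by $e+v-\ip vw\,x$ with $v\in V$, and $v\to0$ as $w\to0$. Put
$b_j=\theta_j\ip w{\xi_j}/\rho$. As before,
\[ \big|1+a_j-\rho\bar\theta_j\ip vw\big|^2\,\frac{1+|w|^2}{1-|v|^2-|\ip vw|^2}
\ \le\ |1+b_j|^2 . \]
Take logarithms, use $\log|1+z|^2=2\re z-\re z^2+O(|z|^3)$, and sum with the
weights $c_j$. By \eqref{balance}, \eqref{CS} and the first equation in
\eqref{theta},
\[ \rho^2|v|^2+|w|^2\ \le\ 2\re\sum c_jb_j-\re\sum c_jb_j^2+o(|v|^2+|w|^2). \]
The $b_j$ are complex linear in $w$. So we can choose the phase of $w$ such that
$\re\sum c_jb_j^2=0$, and then its sign such that $\re\sum c_jb_j\le0$. Letting
$w\to0$ along this ray gives a contradiction.
\qed

We treat positive curvature first.

\begin{Prop}\label{dS}
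If $\kappa=1$, then $F=F_0$.
\end{Prop}
\pf Let $O\subset\tM$ be the open set of points at which $F>F_0$ for some timelike
vector. It suffices to show that $O$ is empty. For then $F$ vanishes on null
vectors by continuity. A spacelike vector is the midpoint of a segment with null
end points on which $F_0=0$, so $F$ vanishes on it by Corollary \ref{convex}.

For a null vector $\xi$ with $\ip x\xi\ne0$, let $l_\xi(x)$ be the complex line
spanned by the projection of $\xi$ to $x^\perp$. This projection has square norm
$-|\ip x\xi|^2$. By the reversed Cauchy-Schwarz inequality, the linear form
$\lambda=\ip\cdot\xi/\ip x\xi$ satisfies $|\lambda|\ge F_0$ on timelike vectors,
with equality exactly on $l_\xi(x)$.

Let $x\in O$, and let $\xi$ be a support vector of a timelike $v\in T_x\tM$ with
$F(v)>F_0(v)$. The timelike vectors $w$ with $\lambda(w)=\lambda(v)$ form a ball
whose centre lies on $l_\xi(x)$. Follow a segment in this ball which starts at $v$
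and avoids the centre. Near $v$ we have $F\ge F(v)$, and $F$ is convex up to the
first point where $F=F_0$. Up to that point $F\ge F(v)=|\lambda|>F_0$, so there is
no such point. By continuity and homogeneity, $F\ge|\lambda|$ on all timelike
vectors at $x$.

Proposition \ref{maxprin} now shows that there is exactly one timelike line $l(x)$
on which $F=F_0$, namely $l_\xi(x)$. The same argument applies to the support
vectors of every timelike vector outside $l(x)$. Hence
\begin{equation}\label{linear}
F(w)=|\ip we|\qquad\text{for all timelike }w\in T_x\tM,
\end{equation}
where $e$ is a unit vector in $l(x)$. A limit of moduli of linear forms is again
such a modulus, and $F_0$ is not one. So $O$ is closed. Assume that it is not
empty. Then $O=\tM$, and $l$ is continuous by \eqref{linear}.

\smallskip\noindent
{\bf Claim:} Near each point $x$ we have $l=l_\xi$ for a unique null line $[\xi]$.

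\smallskip
The null lines with $l_\xi(x)=l(x)$ are given by $\xi=x+\theta e$ with
$|\theta|=1$. For $w\perp x,e$ the line $l_\xi([x+w])$ is spanned by
$e-\bar\theta w+O(|w|^2)$. So the derivative of $l_\xi$ at $x$ determines $[\xi]$.
This gives uniqueness.

For existence, choose a unitary frame near $x$. It identifies the timelike lines
at each point with complex hyperbolic space, whose distance is given by
$\cosh d(\bC e_1,\bC e_2)=|\ip{e_1}{e_2}|$ for unit vectors. Use normal coordinates
centred at $l(x)$. Fix $u_0\ne0$, let $\xi_\pm$ be support vectors for the lines
$\pm u_0$ at $x$, and put $l_\pm=l_{\xi_\pm}$. By \eqref{minorant} and
\eqref{linear},
\[ d(\pm u,l(x'))\ \ge\ d(\pm u,l_\pm(x')) \]
for $u$ near $u_0$ and $x'$ near $x$. As $x'\to x$, the points $l$ and $l_\pm$ tend
to the origin, where $d(\pm u,\cdot)$ has gradient $\mp u/|u|$. So, uniformly in
$u$,
\[ (l-l_+)\cdot u\le o(|l-l_+|),\qquad (l-l_-)\cdot u\ge-o(|l-l_-|). \]
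Since $u$ ranges over an open set, it follows that
\begin{equation}\label{squeeze}
|l-l_+|\le C\,|l_+-l_-|
\end{equation}
near $x$, and then that $(l_+-l_-)\cdot u\ge-o(|l_+-l_-|)$. The smooth map
$l_+-l_-$ vanishes at $x$, so the last inequality forces its derivative at $x$ to
vanish as well. Hence $[\xi_+]=[\xi_-]$, and \eqref{squeeze} proves the claim.

By the claim, $[\xi]$ is locally constant, hence constant and $\Gamma$-invariant.
It satisfies $\ip x\xi\neq0$ everywhere. This contradicts Lemma \ref{fixed}.
\qed

In the next three lemmas we assume that $\kappa=-1$ and $n\ge2$. Then $F_0$
vanishes on causal vectors. For a null vector $\nu\in E$ we put
$H_\nu=Y\cap\bP(\nu^\perp)$.

\begin{Lem}\label{hyperplane}
Let $\nu\in T_x\tM$ be null with $F(\nu)=0$. Then $F=F_0$ on
$\nu^\perp\cap T_x\tM$, and $H_\nu$ lifts through $x$.
\end{Lem}
\pf Let $v\in\nu^\perp\cap T_x\tM$. The function $F_0$ is constant on $v+\bC\nu$, so
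$t\mapsto F(v+t\nu)$ is convex on $\bC$. By continuity of $F$ it is $o(|t|)$ at
infinity. Hence it is constant.

Suppose that $F(v)>F_0(v)$, and let $\xi$ be a support vector of $v$. Then
$|\ip{v+t\nu}\xi|$ has a local maximum at $t=0$, so $\xi\perp\nu$. The projection
of $\xi$ to $x^\perp$ has square norm $|\ip x\xi|^2$ and lies in the positive
semidefinite space $\nu^\perp\cap x^\perp$. The Cauchy-Schwarz inequality gives
$F(v)=|\ip v\xi/\ip x\xi|\le F_0(v)$, a contradiction.

Finally, by \eqref{transv}, $H_\nu$ consists of the points $[x+v]$ with
$v\in\nu^\perp\cap x^\perp$ and $\ip vv<1$. All these $v$ belong to $\mathcal D$.
\qed

\begin{Lem}\label{timelike}
If $F$ vanishes on one timelike vector, then $F=F_0$.
\end{Lem}
\pf Let $\mathcal P$ be the connected manifold of pairs $(x,W)$, where $x\in\tM$ and
$W\subset E$ is a negative definite plane containing $x$. Call $(x,W)$ \emph{good}
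if the sphere $\bP(W)\subset Y$, with at most one point removed, lifts through $x$.
By hypothesis a good pair exists.

Let $(x,W)$ be good and let $\sigma$ be the lift, with maximal domain. By Lemma
\ref{estimates} the map $u\mapsto[e_{\sigma(u)}]$ is Lipschitz, so it extends to
the whole sphere. If a point $p$ is missing from the domain, then $\sigma(u)$
leaves every compact set as $u\to p$. By Lemma \ref{ends} the value at $p$ is then
a null line $[\xi]$ orthogonal to $p$.

For $W'$ close to $W$ define
\[ \Phi:\bP(W)\to\bP(W'),\qquad \Phi(u)=\bP(W')\cap\bP(e_{\sigma(u)}^\perp). \]
These intersections are uniformly transversal by \eqref{transv}, and $\Phi$ is the
identity for $W'=W$. So $\Phi$ is close in Lipschitz norm to the map induced by the
projection $W\to W'$. In particular it is a homeomorphism. By Lemma
\ref{estimates} (i) we can define a lift $\sigma'$ by
\[ \sigma'(\Phi(u))=s_{\sigma(u)}(\Phi(u)). \]
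If $\sigma$ is defined everywhere, so is $\sigma'$. Otherwise $\sigma'$ misses
exactly the point $\Phi(p)=\bP(W')\cap\bP(\xi^\perp)$. It does not extend to that
point, because it stays within $h$-distance $1$ of $\sigma$.

Since $\dev$ is injective near $x$, the lift $\sigma'$ passes through $x'$ whenever
$(x',W')\in\mathcal P$ is close to $(x,W)$. Thus all pairs in a neighbourhood of
$(x,W)$ are good. The size of this neighbourhood is uniform on compact subsets of
$\mathcal P$, because the constants of Lemma \ref{estimates} are. So all pairs are
good, and either every lift has a missing point or none has.

In the first case the missing points of nearby pairs fill an open subset of
$\bP(\xi^\perp)$. Hence $[\xi]$ is locally constant on $\mathcal P$, so it is
constant and $\Gamma$-invariant. Moreover $\ip x\xi\ne0$, since $p$ is the only
point of $\bP(W)$ orthogonal to $\xi$. This contradicts Lemma \ref{fixed}.

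In the second case $F$ vanishes on all timelike vectors, and by continuity on all
null vectors. As $n\ge2$, every spacelike tangent vector is orthogonal to a null
one. So $F=F_0$ by Lemma \ref{hyperplane}.
\qed

\begin{Lem}\label{pencil}
Suppose that $F>0$ on all timelike vectors. Then there is a $\Gamma$-invariant
isotropic complex plane $\Pi\subset E$ such that, for every $x\in\tM$, the
hypersurface $H_\nu$ with $[\nu]=\Pi\cap x^\perp$ lifts through $x$.
\end{Lem}
\pf By Proposition \ref{maxprin}, $F$ vanishes at each $x$ on a null line
$[\nu(x)]$. This line is unique. Indeed, two distinct null lines in $T_x\tM$
contain vectors joined by a segment with timelike interior, and $F$ would vanish
on that segment by Corollary \ref{convex}. So $[\nu]$ is continuous and
equivariant.

By Lemma \ref{hyperplane}, $H_{\nu(x)}$ lifts through $x$. We call the image the
\emph{leaf} of $x$. For a point $x'$ of this leaf, $H_{\nu(x)}$ contains
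$[x'+t\nu(x)]$ for all $t\in\bC$. Hence $[\nu(x')]=[\nu(x)]$, and the leaves form a
partition of $\tM$.

Fix $x$ and a timelike $e\in T_x\tM$, and lift a small disc $[x+\zeta e]$. Regard
$\nu$ as a function of $\zeta$. By \eqref{transv} we can normalise it so that
\begin{equation}\label{norm}
\ip e{\nu(\zeta)}=1,\qquad\ip x{\nu(\zeta)}=-\zeta .
\end{equation}
Let $[u]\in H_{\nu(\zeta_0)}$, and take a small ball, on which $\dev$ is injective,
around the corresponding point of the leaf of $\zeta_0$. For $\zeta\ne\zeta_0$ near
$\zeta_0$ the leaf of $\zeta$ also passes through this ball, and the two leaves are
disjoint. So there is $r>0$ with $\ip{u+z}{\nu(\zeta)}\neq0$ for all
$z\perp\nu(\zeta_0)$ with $|z|<r$. Together with \eqref{norm} this gives
\begin{equation}\label{lip}
|\nu(\zeta)-\nu(\zeta_0)|\ \le\ C\,|\ip u{\nu(\zeta)-\nu(\zeta_0)}| .
\end{equation}
For $u=x+\zeta_0e$ the right hand side is $C|\zeta-\zeta_0|$, and one ball serves
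for all small $\zeta,\zeta_0$. Thus $\nu$ is Lipschitz.

Consider a point where $\nu$ is differentiable. Let $\nu_1,\nu_2$ be the partial
derivatives with respect to the real and imaginary parts of $\zeta$, and let
$\dot\nu$ be a non-trivial real combination of them. By \eqref{norm},
$\dot\nu\neq0$. By \eqref{lip}, $\ip u{\dot\nu}\ne0$ for every timelike
$u\in\nu^\perp$. Replacing $u$ by $u+t\nu$ shows that $\dot\nu\perp\nu$. Moreover
$\dot\nu$ is not spacelike, because in $\nu^\perp/\bC\nu$, which has signature
$(n-1,1)$, every spacelike vector is orthogonal to a timelike one.

The one-form $\ip{d\nu}\nu$ thus vanishes almost everywhere. Its weak exterior
derivative vanishes too, which means that $\ip{\nu_1}{\nu_2}$ is real almost
everywhere. The Hermitian form is then negative semidefinite on the \emph{complex}
span of $\nu_1$ and $\nu_2$. In view of the signature, these vectors are linearly
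dependent over $\bC$ modulo $\nu$. Now \eqref{norm} forces $\nu_2=-i\nu_1$, so
$\nu$ is antiholomorphic by Weyl's lemma.

The function $\ip{\nu(\zeta)}{\nu(\zeta')}$ is antiholomorphic in $\zeta$,
holomorphic in $\zeta'$ and zero on the diagonal. So it vanishes identically. Since
$[\nu]$ is not constant on the disc, the vectors $\nu(\zeta)$ span an isotropic
subspace $\Pi$ of dimension at least two, hence exactly two. The leaf of every
point near $x$ meets the disc. Therefore $\Pi$ is the span of the values of $\nu$
on any small neighbourhood of $x$. It is locally constant, hence constant and
$\Gamma$-invariant.
\qed

\pf (of Theorem \ref{main}) We may assume that $M$ is connected and that $n\ge1$.
If $\kappa=1$, we apply Proposition \ref{dS} and \eqref{criterion}. If $\kappa=-1$
and $n=1$, replacing $g$ by $-g$ leads back to this case. So let $\kappa=-1$ and
$n\ge2$, and suppose that $M$ is incomplete. By Lemma \ref{timelike}, $F>0$ on all
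timelike vectors. Let $\Pi$ be given by Lemma \ref{pencil}, and consider the
submersion
\[ \pi:Y\to\bP(\Pi),\qquad\pi([z])=\Pi\cap z^\perp . \]
Its fibres are the connected hypersurfaces $H_\nu$ with $\nu\in\Pi$. We shall
attach to each leaf a second point of $\bP(\Pi)$.

For $x\in\tM$ identify $A_x=\bP(\Pi)\setminus\{[\nu(x)]\}$ with the complex affine
line $\{\xi\in\Pi\mid\ip x\xi=1\}$. Its affine structure depends only on the leaf
of $x$, and so does its Euclidean distance up to scale. Call a compact set
$D\subset A_x$ \emph{admissible} if $\pi^{-1}(\bP(\Pi)\setminus D)$ lifts through
$x$. This notion also depends only on the leaf.

For $c\in A_x$ choose a timelike $e\in T_x\tM$ orthogonal to $c$. This is possible
because $\{x,c\}^\perp$ has signature $(n-1,1)$. Normalise $\nu=\nu(x)$ by
$\ip e\nu=1$. Then $\pi([x+\zeta e])=c-\nu/\bar\zeta$. If a disc $|\zeta|<R$ in
this complex line lifts, the leaves through it provide a lift of the whole preimage
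under $\pi$ of its image. The converse is obvious. Hence the closed disc with
centre $c$ is admissible exactly if its radius is at least
\[ r_x(c)=|\nu|\,F(e). \]
This function is positive, and it is continuous in $(x,c)$.

The complement in $\bP(\Pi)$ of the union of two closed discs of $A_x$ is
connected. So the lifts belonging to two admissible discs agree where both are
defined, and the intersection of the discs is admissible. It cannot be empty, since
$r_x>0$. Therefore $r_x(c)+r_x(c')\ge|c-c'|$, and $r_x$ is proper, locally
uniformly in $x$. Its minimum is attained at a single point $\xi(x)$, because the
intersection of two distinct discs of equal radius lies in a smaller disc. The map
$x\mapsto[\xi(x)]$ is continuous, equivariant and constant on leaves.

Define $Z(x)=(\grad\beta_\xi)(x)$ with $\xi=\xi(x)$. This is a continuous vector
field on $M$. For each fixed $\xi\in\Pi$ the field $\grad\beta_\xi$ is tangent to
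the fibres of $\pi$, because $\Pi$ is isotropic. In local coordinates adapted to
$\pi$, its divergence therefore involves only derivatives along the fibres. Since
$[\xi(x)]$ is constant in these directions, we can integrate by parts along the
fibres and use \eqref{div}. We obtain
\[ \int_M Z(\varphi)\,d\mathrm{vol}_g=-c_0\int_M\varphi\,d\mathrm{vol}_g \]
for every smooth $\varphi$ supported in such a chart. By a partition of unity the
same holds for $\varphi=1$. This is impossible, because $c_0\neq0$.
\qed

The first consequence is a complex version of the Calabi-Markus phenomenon
\cite{CM}, now without a completeness hypothesis.

\begin{Cor}\label{positive}
There is no compact pseudo-K\"ahler manifold of signature $(2n,2)$, $n\ge1$, with
constant positive holomorphic sectional curvature.
\end{Cor}
\pf By Theorem \ref{main} such a manifold, if connected, is a quotient
$\Gamma\backslash Y$ by a properly discontinuous group. Let $E_+\subset E$ be a
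positive definite hyperplane. The compact set $\bP(E_+)\subset Y$ meets each of its
translates, since $\dim E\ge3$. So $\Gamma$ is finite. But $Y$ is not compact.
\qed

\begin{Cor}\label{negative}
Let $Y$ be complex anti-de Sitter space of complex dimension $n+1$. The assignment
$\Gamma\mapsto\Gamma\backslash Y$ is a bijection from the conjugacy classes of
subgroups of $PU(n,2)$ acting freely, properly discontinuously and cocompactly on
$Y$ to the isomorphism classes of compact connected pseudo-K\"ahler manifolds of
signature $(2n,2)$ and holomorphic sectional curvature $-4$.
\end{Cor}
\pf Surjectivity follows from Theorem \ref{main}. An isomorphism between two
quotients lifts to a holomorphic isometry of $Y$, that is, to an element of
$PU(n,2)$ which conjugates the two groups.
\qed

\noindent
{\bf Remark:} For $n=2m$, every torsion-free cocompact lattice in
$Sp(m,1)\subset SU(2m,2)$ gives such a quotient \cite{Ku}. These are the twistor
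spaces mentioned in the introduction. For $n=2$ the space $Y$ is locally
isomorphic to $SO(4,2)/U(2,1)$, and there are further examples \cite{MST}. Our proof
uses both the index and the integrability of $J$. It says nothing about higher
index, or about the strict nearly K\"ahler space form $G_2^*/SU(2,1)$.

\end{document}
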